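\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Om}{\Omega}
\newcommand{\dr}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathbf{A}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\av}{\mathbf{a}}
\newcommand{\bv}{\mathbf{b}}
\newcommand{\cv}{\mathbf{c}}
\newcommand{\jv}{\mathbf{j}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\mj}{\mathcal}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\title{A sharp criterion for the existence of superconducting solutions with variable magnetic field: case of dimension 2}
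\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the planar Ginzburg-Landau equations have a superconducting solution, of any energy, if and only if the lowest eigenvalue of the magnetic Neumann Laplacian is less than $\kappa^2$. The only hypothesis is $\kappa\geq\kappa_0$, where $\kappa_0$ is an absolute constant: the sample is any bounded open set and the applied field is arbitrary. In particular no metastable state survives above the linear critical field. Just below that field we obtain a uniform bound on all solutions. We also show that $\kappa_0$ cannot be smaller than $\sqrt2$, which is twice the type II threshold, and that the criterion fails in dimension 3 for every $\kappa$.
\end{abstract}

\section{Introduction and statement of main results}

Let $\Om\subset\R^2$ be a bounded open set of diameter $\ell$. Let $\F\in L^2_{loc}(\Om,\R^2)$ be a potential of the applied field $\beta=\curl\F$. For a vector potential $\A$ we write
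$$q_{\A}(u)=\int_\Om|(i\nabla+\A)u|^2dx,$$
and for $B>0$ we set
$$\mj D=\{u\in L^4(\Om):(i\nabla+B\F)u\in L^2(\Om)\},\qquad
\la_1(B\F)=\inf_{u\in\mj D\setminus\{0\}}\frac{q_{B\F}(u)}{\|u\|_2^2}.$$
A truncation shows that $\la_1(B\F)$ is the bottom of the spectrum of the Neumann realization of $(i\nabla+B\F)^2$. If $\Om$ is Lipschitz and $\F$ is bounded, then $\mj D=H^1(\Om)$.

\paragraph{The Ginzburg-Landau equations}~\\
We fix a simply connected open set $\widehat\Om\supset\Om$. The usual choices are $\Om$ with its holes filled, and $\R^2$. For $\kappa,\sigma>0$ and $B=\kappa\sigma$, the energy is
$$\mj G(\psi,\A)=\int_\Om\Big\{|(i\nabla+B\A)\psi|^2-\kappa^2|\psi|^2+\frac{\kappa^2}2|\psi|^4\Big\}dx+B^2\int_{\widehat\Om}|\curl(\A-\F)|^2dx.$$
It depends on $\A$ through the induced potential $\av=B(\A-\F)$. We take $\psi\in\mj D$, and $\av\in L^4(\Om)\cap L^2_{loc}(\widehat\Om)$ with $\curl\av\in L^2(\widehat\Om)$. We put
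$$\rho=|\psi|^2,\qquad \jv=\Re\big(\overline\psi\,(i\nabla+B\F+\av)\psi\big),\qquad h=\mathbf 1_{\widehat\Om}\curl\av,$$
and extend these functions by zero to $\R^2$. A \emph{solution} is a critical point of $\mj G$. This means that, for all $v\in\mj D$ and $\bv\in\mj C_0^\infty(\R^2,\R^2)$,
\begin{gather}
\Re\int_\Om\Big\{(i\nabla+B\F+\av)\psi\cdot\overline{(i\nabla+B\F+\av)v}+\kappa^2(\rho-1)\psi\overline v\Big\}dx=0,\label{GL1}\\
\int_{\R^2}h\curl\bv\,dx+\int_\Om\jv\cdot\bv\,dx=0.\label{GL2}
\end{gather}
A solution is \emph{superconducting} if $\psi\neq0$. If $\psi=0$, then $h=0$ by (\ref{GL2}), and the solution is the normal state $(0,\F)$ up to a change of gauge. The normal state is linearly stable exactly when $\la_1(\kappa\sigma\F)\geq\kappa^2$.

\paragraph{Known results}~\\
Giorgi and Phillips \cite{GP} proved that a strong enough uniform field leaves no superconducting solution. The asymptotic study of $\la_1$ is motivated by the expectation that this breakdown happens exactly when the normal state becomes linearly stable. For a smooth simply connected sample in a uniform field, Fournais and Helffer confirmed this when $\kappa$ exceeds a constant depending on the sample; see \cite{FH1}, \cite[Chapter 13]{FH3}, and \cite{FH2} for dimension 3. Raymond \cite[Section 6]{Ra} uses the version of their theorem for a variable field with $0<\Theta_0\inf_{\dr\Om}\beta<\inf_\Om\beta$, where $\Theta_0$ is the de Gennes constant. Corners, pinning and magnetic steps are studied in \cite{BF}, \cite{At} and \cite{As}.

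All these works fix $\Om$ and $\beta$ and let $\kappa$ tend to infinity, and they use information on where $\psi$ concentrates. Their threshold for $\kappa$ therefore depends on the sample and on the field. Léna and Sundqvist \cite{LS} have recently shown that $\la_1$ is increasing at all field strengths in a disk, and they point out that this nonlinear restriction remains even in that case.

\paragraph{The criterion in dimension 2}~\\
Our main result removes every assumption on the sample and on the field.

\begin{theo}\label{main}
There is an absolute constant $\kappa_0$ with the following property. For all $\Om$, $\widehat\Om$ and $\F$ as above, all $\sigma>0$ and all $\kappa\geq\kappa_0$, the system (\ref{GL1})-(\ref{GL2}) has a superconducting solution if and only if
$$\la_1(\kappa\sigma\F)<\kappa^2.$$
\end{theo}

The difficult implication is the case $\delta=0$ of the following estimate.

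\begin{theo}[Uniform bound on all solutions]\label{bound}
There are absolute constants $\kappa_0$ and $C$ such that the following holds. Let $\kappa\geq\kappa_0$, set $\delta=(\kappa^2-\la_1(\kappa\sigma\F))_+$, and assume that $\delta\ell^2\leq1$. Then every solution satisfies
$$\|\psi\|_4^2\leq\frac{2\delta|\Om|^{1/2}}{\kappa^2},\qquad\|h\|_2\leq C\|\psi\|_4^2.$$
\end{theo}

\begin{rem}
\begin{enumerate}
\item No bound on the energy or on the winding numbers of the solution is assumed. Theorem \ref{main} thus excludes persistent currents and all other metastable states when the normal state is linearly stable.
\item The sample may have any size, any number of holes and any boundary. The field may vanish, jump or change sign. The proof is unchanged if a bounded real potential is added to the operator, as in models with pinning.
\item We have not computed $\kappa_0$, and we do not know its optimal value.
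\end{enumerate}
\end{rem}

\paragraph{Optimality of the hypotheses}~\\
The order of the transition is known to depend on $\kappa$ (see \cite{Ch}), and one might expect Theorem \ref{main} to hold for every type II material, that is for $\kappa>1/\sqrt2$. With variable fields this is false.

\begin{theo}[The threshold is at least $\sqrt2$]\label{sqrt2}
Let $0<\kappa<\sqrt2$ and $\sigma>0$. There are a disk $\Om$ and $\F\in\mj C^\infty(\overline\Om,\R^2)$ such that $\la_1(\kappa\sigma\F)>\kappa^2$ and $\inf\mj G<0$. In particular there is a superconducting solution.
\end{theo}

The dimension also matters. For $\Om\subset\R^3$ we define $\mj G$ by the same formula, with $\widehat\Om=\R^3$ and $\A-\F\in\dot H^1(\R^3)$, as in \cite{FH2}.

\begin{theo}[Hysteresis in dimension 3]\label{dim3}
Let $\kappa,\sigma>0$ be arbitrary. There are a solid torus $\Om\subset\R^3$ and $\F\in\mj C^\infty(\overline\Om,\R^3)$ such that $\la_1(\kappa\sigma\F)>\kappa^2$ and $\mj G$ has a critical point $(\psi,\A)$ with $\psi$ a nonzero constant. It is a local minimizer: $\mj G(\psi',\A')\geq\mj G(\psi,\A)$ for every finite energy pair with $\|\psi'-\psi\|_\infty$ small enough.
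\end{theo}

\begin{rem}
\begin{enumerate}
\item The applied fields in both examples are non-uniform. We do not know whether Theorem \ref{main} holds in dimension 3 for uniform fields.
\item Our spectral tool, Proposition \ref{maximal}, is valid in every dimension, so by Theorem \ref{dim3} it cannot suffice to prove Theorem \ref{main}. We also use that the induced field of a planar sample vanishes outside its convex hull.
\end{enumerate}
\end{rem}

\paragraph{Organization of the paper}~\\
Section 2 bounds the effect of a change of magnetic field on $\la_1$. In Section 3 we deduce that the induced field of a solution is almost constant on every disk that carries about one flux quantum. Section 4 shows that a compactly supported field with this property has small total flux, which gives Theorem \ref{bound}. The two counterexamples are built in Section 5. In Section 6 we complete the proof of Theorem \ref{main} and apply it to the third critical field.

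The letter $C$ denotes constants that depend at most on the dimension, unless stated otherwise.

\section{A lower bound under a change of field}

In Sections 2.1 and 2.2, $\Om$ is a bounded open subset of $\R^d$ with $d\geq2$. We write $\A_0=B\F$. The space $\mj D$ is stable under multiplication by Lipschitz functions.

Let $\bv$ be a bounded vector field and $W\geq0$ a bounded function on $\Om$. We say that $W$ \emph{controls} $\bv$ if, for every bounded vector field $\cv$ and every bounded real function $V$,
\begin{multline*}
q_{\A_0+\cv}(u)+\int_\Om V|u|^2\geq0\quad\forall u\in\mj D\\
\Longrightarrow\quad q_{\A_0+\cv+\bv}(u)+\int_\Om(V+W)|u|^2\geq0\quad\forall u\in\mj D.
\end{multline*}
Two properties follow from the definition and dominated convergence. If $W_1$ controls $\bv_1$ and $W_2$ controls $\bv_2$, then $W_1+W_2$ controls $\bv_1+\bv_2$. If $W$ controls each term of a uniformly bounded sequence converging pointwise, then it controls the limit.

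\subsection{Partition of unity}
We begin with a continuous version of the IMS localization formula. Gaussian weights are used in a related way to prove Lipschitz continuity of spectral edges in \cite{Co,CP}.

\begin{lem}\label{gauss}
If $f$ and $g$ are real Lipschitz functions on $\R^d$, then $\frac12(|\nabla f|^2+|\nabla g|^2)$ controls $g\nabla f$.
\end{lem}

\begin{proof}
For $s\in\R$ let $w_s=\pi^{-1/4}\exp\big(-\frac12(s-g)^2-isf\big)$. With $\A=\A_0+\cv$ we have
$$(i\nabla+\A)(w_su)=w_s\big[(i\nabla+\A+g\nabla f)u+(s-g)(\nabla f+i\nabla g)u\big].$$
For each $x$, the measure $|w_s(x)|^2ds$ is a probability with mean $g(x)$ and variance $\frac12$. The cross term therefore disappears on integrating in $s$:
$$\int_\R q_{\A}(w_su)\,ds=q_{\A+g\nabla f}(u)+\frac12\int_\Om(|\nabla f|^2+|\nabla g|^2)|u|^2dx.$$
It remains to apply the hypothesis to $w_su$ and integrate in $s$.
\end{proof}

\begin{lem}\label{lip}
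Let $\bv:\R^d\to\R^d$ be $L$-Lipschitz, with $L>0$. Then the constant $dL$ controls $\bv$. If $\bv$ vanishes outside a bounded open set $O$, then $CL\mathbf 1_O$ controls $\bv$.
\end{lem}

\begin{proof}
For the first claim, apply Lemma \ref{gauss} to $f=L^{1/2}x_j$ and $g=L^{-1/2}b_j$, and sum over $j$.

For the second, take a Whitney decomposition of $O$ \cite[Chapter VI]{St}. It provides cubes $Q_n\subset O$ with bounded overlap, with centers $x^n$ and sides $\ell_n$ comparable to their distance to $\R^d\setminus O$. It also provides $\varphi_n,\eta_n\in\mj C_0^\infty(Q_n,[0,1])$ such that
$$\sum_n\varphi_n=\mathbf 1_O,\qquad\eta_n=1\text{ near }\operatorname{supp}\varphi_n,\qquad|\nabla\varphi_n|+|\nabla\eta_n|\leq C/\ell_n.$$
On $Q_n$ we have $|\bv|\leq CL\ell_n$. Set
$$f_{nj}=L^{1/2}\eta_n\,(x_j-x_j^n),\qquad g_{nj}=L^{-1/2}\varphi_nb_j.$$
Then $\sum_jg_{nj}\nabla f_{nj}=\varphi_n\bv$ and $|\nabla f_{nj}|^2+|\nabla g_{nj}|^2\leq CL\mathbf 1_{Q_n}$. By Lemma \ref{gauss} and the bounded overlap, $CL\mathbf 1_O$ controls every partial sum of $\sum_n\varphi_n\bv$. Hence it controls $\bv$.
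\end{proof}

\subsection{Estimate by the maximal function}
Let $M$ denote the Hardy-Littlewood maximal operator.

\begin{prop}\label{maximal}
For $\av\in\mj C_0^\infty(\R^d,\R^d)$ and $u\in\mj D$,
$$q_{\A_0+\av}(u)+C\int_\Om M(|\nabla\av|)\,|u|^2dx\geq\la_1(\A_0)\|u\|_2^2.$$
\end{prop}

\begin{proof}
We use Lipschitz truncation, as in \cite{AF}. For a suitable constant $C$, the function $m=CM(|\nabla\av|)$ satisfies (see \cite{BH})
$$|\av(x)-\av(y)|\leq|x-y|\,(m(x)+m(y))\qquad\text{for all }x,y\in\R^d.$$
It is bounded, lower semicontinuous, and tends to $0$ at infinity. So the sets $O_k=\{m>2^k\}$, $k\in\mathbb Z$, are bounded and open, and $O_{k_1}=\emptyset$ for some $k_1$.

The restriction of $\av$ to $\R^d\setminus O_k$ is $2^{k+1}$-Lipschitz. Let $\av_k$ be an extension to $\R^d$ with the same Lipschitz constant (Kirszbraun's theorem). The difference $\av_{k+1}-\av_k$ is $6\cdot2^k$-Lipschitz and vanishes outside $O_k$. For $k_0<k_1$ we have
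$$\av=\av_{k_0}+\sum_{k=k_0}^{k_1-1}(\av_{k+1}-\av_k).$$
Since $\sum_k2^k\mathbf 1_{O_k}\leq2m$, Lemma \ref{lip} shows that $C(2^{k_0}+m)$ controls $\av$. We take $\cv=0$ and $V=-\la_1(\A_0)$ in the definition, and let $k_0\to-\infty$.
\end{proof}

\begin{rem}
The proof writes the field of $\av$ as a sum of Jacobians $dg\wedge df$. Representations of this kind go back to \cite{CLMS}, and were obtained in $L^p$ by Hytönen \cite{Hy}.
\end{rem}

\subsection{Local form in dimension 2}
We recall two standard facts. First, every $h\in L^2(\R^2)$ is the curl of a divergence free field $\av_h\in H^1_{loc}(\R^2)$ with $\|\nabla\av_h\|_2=\|h\|_2$. Second, if $\nabla\theta\in L^4(\Om)$, then $u\mapsto e^{-i\theta}u$ preserves $\mj D$ and $q_{\A+\nabla\theta}(u)=q_\A(e^{-i\theta}u)$.

\begin{cor}\label{local}
There is an absolute constant $\gamma$ with the following property. If $\av\in H^1_{loc}(\R^2,\R^2)$ and if $u\in\mj D$ vanishes outside a disk $D$, then
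$$q_{\A_0+\av}(u)\geq\la_1(\A_0)\|u\|_2^2-\gamma\,\|\curl\av\|_{L^2(D)}\|u\|_4^2.$$
\end{cor}

\begin{proof}
Let $h=\mathbf 1_D\curl\av$. On $D$ we have $\av=\av_h+\nabla\theta$, where $\theta\in H^2(D)$ extends to $H^2(\R^2)$. After a change of gauge we may thus assume that $\av=\av_h$.

Choose $\av_n\in\mj C_0^\infty$ with $\nabla\av_n\to\nabla\av_h$ in $L^2(\R^2)$. By the Poincaré-Sobolev inequality there are constant vectors $\cv_n$ such that $\av_n+\cv_n\to\av_h$ in $L^4(\Om)$. Constant vectors are gradients. So Proposition \ref{maximal} and the boundedness of $M$ on $L^2$ give
$$q_{\A_0+\av_n+\cv_n}(u)\geq\la_1(\A_0)\|u\|_2^2-\gamma\|\nabla\av_n\|_2\|u\|_4^2.$$
Since $u\in L^4(\Om)$, we can pass to the limit.
\end{proof}

\section{Local estimates for solutions}

In Sections 3 and 4, $(\psi,\av)$ is a solution and $\delta=(\kappa^2-\la_1(\A_0))_+$. As $\widehat\Om$ is simply connected, $\av-\av_h$ is a gradient there. We may therefore assume that $\av=\av_h$, so that $\curl\av=h$ on all of $\R^2$.

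Let $K$ be the closed convex hull of $\Om$. By (\ref{GL2}), $h$ is constant on the connected set $\R^2\setminus K$. Since $h\in L^2(\R^2)$, we get
\begin{equation}\label{support}
h=0\quad\text{on }\R^2\setminus K.
\end{equation}

For a disk $D=D(x,r)$, we write $2D=D(x,2r)$ and denote by $h_D$ the mean of $h$ over $D$. We set
$$Y(D)=1+\delta r^2+r\|h\|_{L^2(2D)}.$$

\begin{prop}\label{osc}
For every disk $D$ of radius $r$,
\begin{gather}
\|h-h_D\|_{L^2(D)}\leq C\,Y(D)\,\|\rho\|_2,\label{osc1}\\
r\|h-h_D\|_{L^2(D)}\leq C\kappa^{-2}\,Y(D)^2.\label{osc2}
\end{gather}
\end{prop}

\begin{proof}
Let $\eta\in\mj C_0^\infty(2D,[0,1])$ be equal to $1$ on $D$, with $|\nabla\eta|\leq2/r$. Put
$$u=\eta^2\psi,\qquad n=\|\eta^2\rho\|_2,\qquad Y=Y(D).$$
Then $\|u\|_4^2\leq n$ and $\|u\|_2^2\leq4rn$. For $\bv\in H_0^1(D,\R^2)$ let
$$Q(\bv)=q_{\A_0+\av+\bv}(u)-\kappa^2\|u\|_2^2.$$
Corollary \ref{local}, applied on $2D$, gives
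\begin{equation}\label{lower}
Q(\bv)\geq-n\big(4\delta r+\gamma\|h\|_{L^2(2D)}+\gamma\|\curl\bv\|_2\big).
\end{equation}

\emph{Control of the density.} We take $v=\eta^4\psi$ in (\ref{GL1}). The localization formula gives
\begin{equation}\label{IMS}
Q(0)+\kappa^2n^2=\int|\nabla(\eta^2)|^2\rho\,dx=4\int|\nabla\eta|^2\eta^2\rho\,dx\leq\frac{Cn}r.
\end{equation}
Together with (\ref{lower}) for $\bv=0$, this yields
\begin{equation}\label{density}
n\leq\frac{CY}{\kappa^2r}.
\end{equation}

\emph{Control of the field.} We may assume that $\omega=\|h-h_D\|_{L^2(D)}$ is not zero. Every $g\in L^2(D)$ with mean zero is the curl of some $\bv\in H_0^1(D,\R^2)$ with $\|\nabla\bv\|_2\leq C\|g\|_2$; see \cite{Bo}. The constant does not depend on $D$, by scaling. We choose $g=(h-h_D)/(r\omega)$. Then
$$\|\curl\bv\|_2=\frac1r,\qquad\|\bv\|_4^2\leq Cr\|\nabla\bv\|_2^2\leq\frac Cr,\qquad\int h\curl\bv\,dx=\frac\omega r.$$
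Equation (\ref{GL2}) extends to this $\bv$ by density, because $\jv\in L^{4/3}$. Since $\eta=1$ on $D$, we obtain from (\ref{GL2}) and (\ref{IMS})
$$Q(\bv)=Q(0)+2\int\jv\cdot\bv\,dx+\int|\bv|^2\rho\,dx\leq\frac{Cn}r-\frac{2\omega}r.$$
On the other hand $Q(\bv)\geq-CnY/r$ by (\ref{lower}). Hence $\omega\leq CnY$. This gives (\ref{osc1}) because $n\leq\|\rho\|_2$, and (\ref{osc2}) because of (\ref{density}).
\end{proof}

\section{Control of the induced flux}

The right-hand side of (\ref{osc2}) is quadratic in $h$, so that this inequality says little on a disk carrying a large flux. We will apply it only on a disk where the flux is of order one.

\subsection{A propagation lemma}
For $h\in L^2(\R^2)$ we let
$$y(x,r)=r\|h\|_{L^2(D(x,r))}.$$
This quantity is invariant under the rescaling $h\mapsto t^2h(t\,\cdot)$ of magnetic fields.

\begin{lem}\label{propag}
There is an absolute constant $\eps_0>0$ with the following property. Let $h\in L^2(\R^2)$ vanish outside a compact set $K$ of diameter $\ell>0$. Assume that
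\begin{equation}\label{hyp}
r\|h-h_D\|_{L^2(D)}\leq\eps_0\,(1+y(x,2r))^2
\end{equation}
for every disk $D=D(x,r)$ with $r\leq6\ell$. Then $\ell\|h\|_2<1$.
\end{lem}

\begin{proof}
Suppose that $\ell\|h\|_2\geq1$. After a translation, $K\subset\{0\leq x_1\leq\ell\}$. We select a disk by a penalized minimization, in the spirit of \cite{Ek}. Let
$$S=\{(x,r):y(x,r)\geq1\},\qquad\Phi(x,r)=r+\frac{x_1}{20}.$$
The set $S$ contains $(x,\ell)$ for every $x\in K$. If $(x,r)\in S$, then $r\geq1/\|h\|_2$ and $D(x,r)$ meets $K$. In particular $x_1\geq-r$ and $\Phi(x,r)\geq\frac{19}{20}r$. Since $y$ is continuous, $\Phi$ attains its minimum over $S$ at some $(x,r)$, and $r\leq\frac{21}{19}\ell\leq2\ell$. We have $y(x,r)=1$, for otherwise $r$ could be decreased. After rescaling we may assume that $r=1$.

If $|x'-x|\leq6$, then $\Phi(x',\frac12)<\Phi(x,1)$, and so $y(x',\frac12)<1$. Covering $D(x,6)$ by a fixed number of such disks, we find $y(x,6)\leq C$. We can now apply (\ref{hyp}) on $D(x,3)$. There are a number $c$ and an absolute constant $C_1$ such that
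$$\|h-c\|_{L^2(D(x,3))}\leq C_1\eps_0.$$
From $y(x,1)=1$ we deduce $\sqrt\pi\,|c|\geq1-C_1\eps_0$.

Take $x'=x-(1,0)$ and $r'=\frac{41}{40}$. Then $D(x',r')\subset D(x,3)$, and
$$y(x',r')\geq r'\big(r'\sqrt\pi\,|c|-C_1\eps_0\big)\geq r'^2(1-2C_1\eps_0).$$
This exceeds $1$ if $\eps_0$ is small enough, so $(x',r')\in S$. But $\Phi(x',r')=\Phi(x,1)-\frac1{40}$, which contradicts minimality.
\end{proof}

\subsection{Proof of Theorem \ref{bound}}
Assume that $\delta\ell^2\leq1$. For $r\leq6\ell$ we have $Y(D(x,r))\leq37\,(1+y(x,2r))$. If $\kappa$ exceeds an absolute constant, (\ref{osc2}) therefore implies (\ref{hyp}). By (\ref{support}) and Lemma \ref{propag},
$$\ell\|h\|_2<1.$$

Let $D$ be a disk of radius $2\ell$ centered at a point of $K$. Then $Y(D)\leq7$. The function $h$ is supported in a subset of $D$ of measure at most $|D|/4$, so $|h_D|\,|D|^{1/2}\leq\frac12\|h\|_2$. Hence $\|h\|_2\leq2\|h-h_D\|_{L^2(D)}$, and (\ref{osc1}) gives an absolute constant $C_2$ such that
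\begin{equation}\label{hrho}
\|h\|_2\leq C_2\|\rho\|_2.
\end{equation}
This is the second inequality of the theorem.

Finally we take $v=\psi$ in (\ref{GL1}), and apply Corollary \ref{local} and (\ref{hrho}):
\begin{align*}
\kappa^2\|\rho\|_2^2&=\kappa^2\|\psi\|_2^2-q_{\A_0+\av}(\psi)\leq\delta\|\psi\|_2^2+\gamma\|h\|_2\|\rho\|_2\\
&\leq\delta|\Om|^{1/2}\|\rho\|_2+\gamma C_2\|\rho\|_2^2.
\end{align*}
If also $\kappa^2\geq2\gamma C_2$, then $\|\rho\|_2\leq2\delta|\Om|^{1/2}/\kappa^2$. The proof is complete.\qed

\section{Models and counterexamples}

For $\Lambda>0$ and $\Om\subset\R^d$, consider
$$\mj E_\Lambda(\psi,\av)=q_{\A_0+\av}(\psi)-\Lambda\|\psi\|_2^2+\frac{\kappa^2}2\|\psi\|_4^4+\|\curl\av\|_2^2.$$
Let $R=\sqrt\Lambda/\kappa$. We dilate $\Om$ by $R$ and replace each of $\psi,\av,\A_0$ by its image under $f\mapsto R^{-1}f(\cdot/R)$. This turns $\mj E_\Lambda$ into a positive multiple of $\mj G$, and the condition $\la_1(\A_0)>\Lambda$ into $\la_1(\kappa\sigma\F)>\kappa^2$. It is thus enough to construct the examples for $\mj E_\Lambda$, and we are free to choose $\Lambda$.

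\subsection{A layered model}
For $p\in\C^2$, let $\mj Q(p)=|p|^2-4\Im(\overline{p_1}p_2)$. This Hermitian form has eigenvalues $3$ and $-1$. It is nevertheless nonnegative on gradients after integration against a suitable weight. Related mean Hadamard inequalities are studied in \cite{BKV}.

\begin{lem}\label{layer}
Let $w(t)=|t|^{-1/2}$. For all $f\in\mj C_0^\infty(\R^2,\C)$,
$$\int_{\R^2}w(x_2)\,\mj Q(\nabla f)\,dx\geq0.$$
\end{lem}

\begin{proof}
After a Fourier transform in $x_1$, we must show that
$$\int_\R w\,\big(|v'|^2+k^2|v|^2+2k(|v|^2)'\big)dt\geq0$$
for $k\in\R$ and $v\in\mj C_0^\infty(\R)$. The case $k=0$ is clear, and the substitution $t\mapsto t/k$ reduces the others to $k=1$.

Let $G(t)=|t|^{5/4}K_{5/4}(|t|)$, where $K_\nu$ is the modified Bessel function. It solves $tG''-\frac32G'-tG=0$ for $t\neq0$. It can be written $G=G_1+|t|^{5/2}G_2$, with $G_1,G_2$ even and entire and $G_1(0)>0$. Set
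$$\phi=G+G'=|t|^{5/4}\big(K_{5/4}(|t|)-\operatorname{sgn}(t)K_{1/4}(|t|)\big).$$
Then $\phi\in\mj C^1(\R)$, and $\phi>0$ because $K_{5/4}>K_{1/4}$. Adding the equation for $G$ to its derivative, we get
$$t(\phi''-\phi)=\tfrac12(\phi'+2\phi)\qquad(t\neq0).$$
Put $z=\phi'/\phi$ and $m=w\,(z+2)$. This equation says that $m'=w(1-z^2)$ for $t\neq0$. It also gives $m=2t|t|^{-1/2}(\phi''-\phi)/\phi$. Since
$$\phi''=\tfrac{15}8G_2(0)\operatorname{sgn}(t)|t|^{-1/2}+O(1)\qquad\text{as }t\to0,$$
the function $m$ has the same finite limit on both sides of $0$. So $m$ is locally absolutely continuous on $\R$. We conclude by integrating the identity
$$w\big(|v'|^2+|v|^2+2(|v|^2)'\big)=w\,|v'-zv|^2+(m|v|^2)'.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{sqrt2}}
Here $\Om$ is the unit disk. Fix $\theta>0$ such that $\kappa^2(1+\theta)^2<2$.

\paragraph{Choice of a density and a current}~\\
Let $w_\eps(x_2)$ be a mollification of $w$ by a nonnegative kernel. By translation invariance, Lemma \ref{layer} holds with $w_\eps$ in place of $w$. Fix a real $\zeta\in\mj C_0^\infty(\Om)$ equal to $1$ near the origin. For $f\in\mj C^\infty(\overline\Om)$ we have
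$$\mj Q(\nabla(\zeta f))\leq\zeta^2\mj Q(\nabla f)+\theta\zeta^2|\nabla f|^2+(3+9/\theta)|\nabla\zeta|^2|f|^2.$$
The functions $w_\eps$ are bounded in $L^{3/2}(\Om)$. If $f$ has mean zero, it follows that $\int_\Om w_\eps|f|^2\leq C\|f\|_6^2\leq C\|\nabla f\|_2^2$. Hence there is a constant $L>0$, depending on $\theta$ and $\zeta$ but not on $\eps$, such that the functions
$$\chi=\zeta^2w_\eps,\qquad\rho=(1+\theta)\chi+L$$
satisfy
\begin{equation}\label{P}
P(f):=\int_\Om\big\{\rho|\nabla f|^2-4\chi\,\Im(\dr_1\overline f\,\dr_2f)\big\}dx\geq0.
\end{equation}
As $P$ is unchanged when a constant is added to $f$, (\ref{P}) holds for all $f\in H^1(\Om)$.

Since $w$ is not square integrable near $0$, we have $\|\chi\|_2\to\infty$ as $\eps\to0$. We can therefore fix $\eps$ so that
\begin{equation}\label{ratio}
\frac{\kappa^2}2\|\rho\|_2^2<\|\chi\|_2^2.
\end{equation}

\paragraph{Construction with an electric potential}~\\
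Set
$$u=\sqrt\rho,\qquad\jv=(\dr_2\chi,-\dr_1\chi),\qquad\A_1=\jv/\rho,\qquad U=\frac{\Delta u}u-|\A_1|^2.$$
These functions are smooth on $\overline\Om$, and $u$ is a positive constant near $\dr\Om$. We have $\int\jv\cdot\bv=\int\chi\curl\bv$ for every $\bv$. Expanding the square and integrating by parts, we find
$$q_{\A_1}(fu)+\int_\Om U|fu|^2dx=\int_\Om\big\{\rho|\nabla f|^2+2\jv\cdot\Re(\overline f\,i\nabla f)\big\}dx=P(f).$$
So the form $q_{\A_1}+\int U|\cdot|^2$ is nonnegative and vanishes at $u$.

Let $\bv$ be a smooth field on $\R^2$ with $\curl\bv=-\chi$. For $v=\sqrt\tau\,u$ and $\av=\tau\bv$,
\begin{multline*}
q_{\A_1+\av}(v)+\int_\Om U|v|^2dx+\frac{\kappa^2}2\|v\|_4^4+\|\curl\av\|_2^2\\
=\tau^2\Big(\frac{\kappa^2}2\|\rho\|_2^2-\|\chi\|_2^2\Big)+\tau^3\int_\Om\rho|\bv|^2dx.
\end{multline*}
By (\ref{ratio}) we can fix $\tau>0$ so that this is negative. It remains negative when $U$ is replaced by $U+\mu$ with $\mu>0$ small.

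Choose $\Lambda>0$ such that $U+\mu+\Lambda>0$ on $\overline\Om$. Then choose a real $g\in\mj C_0^\infty(\Om)$ with $g^2$ close to $U+\mu+\Lambda$ in $L^2(\Om)$. Since $H^1(\Om)\subset L^4(\Om)$, a close enough choice ensures that
\begin{gather}
\inf_{\|\varphi\|_2=1}\Big(q_{\A_1}(\varphi)+\int_\Om g^2|\varphi|^2dx\Big)>\Lambda,\label{e1}\\
q_{\A_1+\av}(v)+\int_\Om(g^2-\Lambda)|v|^2dx+\frac{\kappa^2}2\|v\|_4^4+\|\curl\av\|_2^2<0.\label{e2}
\end{gather}

\paragraph{Removal of the electric potential}~\\
We replace $g^2$ by a rapidly oscillating magnetic potential, which is a standard homogenization device. Let
$$\xi_n=\frac{\sqrt2}n\,g\sin(nx_1),\qquad\cv_n=(\dr_2\xi_n,-\dr_1\xi_n).$$
Then $\cv_n\rightharpoonup0$ and $|\cv_n|^2\rightharpoonup g^2$ weakly-$*$ in $L^\infty(\Om)$. An integration by parts gives, for $\varphi\in H^1(\Om)$,
$$\Big|\int_\Om\cv_n\cdot\Re(\overline\varphi\,i\nabla\varphi)\,dx\Big|=2\Big|\int_\Om\xi_n\,\Im(\dr_1\overline\varphi\,\dr_2\varphi)\,dx\Big|\leq\|\xi_n\|_\infty\|\nabla\varphi\|_2^2.$$
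Consequently, if $\A$ is bounded and $\varphi_n\rightharpoonup\varphi$ in $H^1(\Om)$, then
$$q_{\A+\cv_n}(\varphi_n)-q_\A(\varphi_n)\longrightarrow\int_\Om g^2|\varphi|^2dx.$$

We apply this first to normalized ground states of $q_{\A_1+\cv_n}$, which are bounded in $H^1(\Om)$. With (\ref{e1}) and lower semicontinuity we obtain $\la_1(\A_1+\cv_n)>\Lambda$ for large $n$. We then apply it to $\varphi_n=v$ and $\A=\A_1+\av$. With (\ref{e2}) we obtain $\mj E_\Lambda(v,\av)<0$ for $\A_0=\A_1+\cv_n$ and large $n$. A minimizer exists by Lemma \ref{exist} below, and it is a superconducting solution.\qed

\subsection{Proof of Theorem \ref{dim3}}

\paragraph{A current whose field does not vanish on the sample}~\\
In cylindrical coordinates $(r,\vartheta,z)$, let
$$\Psi=1-(r-R)^2-z^2,\qquad\Om=\{\Psi>0\},\qquad\mathbf P=\curl(\Psi\,\mathbf e_\vartheta/r),$$
where $R>1$ will be large. For small $\eps>0$ set
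$$\X=\eps\mathbf P+\sqrt{1-\eps^2|\mathbf P|^2}\;\mathbf e_\vartheta.$$
This field is smooth on $\overline\Om$, has length one, is divergence free and is tangent to $\dr\Om$. Let $\av_0=(-\Delta)^{-1}(\mathbf 1_\Om\X)$. Then $\av_0\in\dot H^1(\R^3)$ is divergence free, $\curl\curl\av_0=\mathbf 1_\Om\X$, and the restriction of $\av_0$ to $\Om$ is smooth up to the boundary.

We claim that $R$ and $\eps$ can be chosen so that $\curl\av_0$ does not vanish on $\overline\Om$. The part of $\X$ along $\mathbf e_\vartheta$ is axisymmetric, so it generates a field orthogonal to $\mathbf e_\vartheta$. The part $\eps\mathbf P$ generates the field $\eps\Psi_+\mathbf e_\vartheta/r$. Thus $\mathbf e_\vartheta\cdot\curl\av_0>0$ in $\Om$.

For the boundary, take first $\eps=0$. In the Biot-Savart integral, the points at distance more than $s$ contribute $O(1/s)$, uniformly in $R$. As $R\to\infty$, the field on $\dr\Om$ therefore approaches that of a straight wire of radius one, and its length tends uniformly to $\frac12$. We fix $R$ large. The field is then nonzero on $\dr\Om$ for small $\eps$, by continuity. This proves the claim.

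We now use the following result of Lu and Pan \cite{LP} (see also \cite[Chapter 9]{FH3}). If a smooth potential on a smooth bounded domain of $\R^3$ has a field that does not vanish on the closure, then its lowest Neumann eigenvalue grows at least linearly with the field strength. So there is $c>0$ such that
\begin{equation}\label{LP}
\la_1(B\av_0)\geq cB\qquad\text{for all large }B.
\end{equation}

\paragraph{The solution}~\\
Let $t=4\kappa^2/c$. For $N$ large, set
$$\Lambda=t^2+\kappa^2N,\qquad\psi=\sqrt N,\qquad\av=-Nt\,\av_0,\qquad\A_0=t\X-\av.$$
The total potential in $\Om$ is $t\X$. We have $(i\nabla+t\X)^2\psi=t^2\psi=(\Lambda-\kappa^2|\psi|^2)\psi$, and the Neumann condition holds because $\X$ is tangent to $\dr\Om$. The current is $\jv=Nt\mathbf 1_\Om\X=-\curl\curl\av$. So $(\psi,\av)$ is a critical point of $\mj E_\Lambda$.

Since $|\X|=1$, we have $q_{\A_0}(u)\geq\frac12q_{Nt\av_0}(u)-t^2\|u\|_2^2$. Take $N$ so large that (\ref{LP}) applies with $B=Nt$ and that $\kappa^2N>2t^2$. Then
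$$\la_1(\A_0)\geq\tfrac12cNt-t^2=2\kappa^2N-t^2>\Lambda.$$

\paragraph{Local minimality}~\\
Let $\psi'\in H^1(\Om)$ be uniformly close to $\sqrt N$, and let $\av'=\av+\bv$. We can write $\psi'=fe^{i\varphi}$ with $f>0$ and a real, single valued $\varphi\in H^1(\Om)$. Put $n=f^2-N$ and $\mathbf Z=\bv-\nabla\varphi$. In the expansion of the energy, the linear terms cancel by the equations and by $\int_\Om\X\cdot\nabla\varphi=0$. We are left with
\begin{multline*}
\mj E_\Lambda(\psi',\av')-\mj E_\Lambda(\psi,\av)\\
=\int_\Om\Big\{|\nabla f|^2+f^2|\mathbf Z|^2+2tn\,\X\cdot\mathbf Z+\frac{\kappa^2}2n^2\Big\}dx+\|\curl\bv\|_2^2.
\end{multline*}
The integrand is nonnegative wherever $\kappa^2f^2\geq2t^2$. This holds throughout $\Om$ if $\|\psi'-\psi\|_\infty$ is small, because $\kappa^2N>2t^2$.\qed

\section{Application to the third critical field}

We return to dimension 2.

\paragraph{End of the proof of Theorem \ref{main}}~\\
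The existence of minimizers is classical for smooth data. We give the argument in our setting.

\begin{lem}\label{exist}
For all $\kappa,\sigma>0$, the functional $\mj G$ has a minimizer.
\end{lem}

\begin{proof}
We have $\mj G\geq-\kappa^2|\Om|/2$. Along a minimizing sequence $(\psi_n,\av_n)$, the quantities $\|\psi_n\|_4$, $\|h_n\|_2$ and $q_{\A_0+\av_n}(\psi_n)$ are bounded. After a change of gauge, $\av_n$ is the field $\av_{h_n}$, normalized to have mean zero on a disk containing $\Om$.

Along a subsequence, $\nabla\av_n\rightharpoonup\nabla\av$ in $L^2(\R^2)$, $\av_n\to\av$ in $L^4(\Om)$ and $\psi_n\rightharpoonup\psi$ in $L^4(\Om)$. Hence $(i\nabla+\A_0+\av_n)\psi_n\rightharpoonup(i\nabla+\A_0+\av)\psi$ in $L^2(\Om)$, and $\psi\in\mj D$. The sequence $\psi_n$ is bounded in $W^{1,4/3}_{loc}(\Om)$, so it converges in $L^2_{loc}(\Om)$. Being bounded in $L^4(\Om)$, it converges in $L^2(\Om)$. The other terms of $\mj G$ are weakly lower semicontinuous, so the limit is a minimizer.
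\end{proof}

Suppose that $\la_1(\kappa\sigma\F)<\kappa^2$. Then $\mj G(\tau u,\F)<0$ for a suitable $u\in\mj D$ and small $\tau>0$. Every minimizer is therefore a superconducting solution. Suppose instead that $\la_1(\kappa\sigma\F)\geq\kappa^2$ and $\kappa\geq\kappa_0$. Then Theorem \ref{bound} applies with $\delta=0$, and every solution has $\psi=0$. This proves Theorem \ref{main}.\qed

\paragraph{The critical fields}~\\
As in \cite{FH2,FH3}, we consider the sets
\begin{align*}
\mj N^{loc}(\kappa)&=\{\sigma>0:\la_1(\kappa\sigma\F)<\kappa^2\},\\
\mj N(\kappa)&=\{\sigma>0:\mj G\text{ has a minimizer with }\psi\neq0\},\\
\mj N^{sc}(\kappa)&=\{\sigma>0:\text{there is a superconducting solution}\}.
\end{align*}
Each of them defines an upper critical field, its supremum, and a lower critical field, the infimum of its complement in $(0,\infty)$. We have just seen that $\mj N^{loc}\subset\mj N\subset\mj N^{sc}$. Theorem \ref{main} now gives the following statement.

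\begin{cor}
For every sample, every applied field and every $\kappa\geq\kappa_0$,
$$\mj N^{sc}(\kappa)=\mj N(\kappa)=\mj N^{loc}(\kappa).$$
In particular the three upper critical fields coincide, and so do the three lower ones.
\end{cor}

Any estimate on $\la_1$, such as the expansion of \cite{Ra}, thus determines with the same accuracy the field at which the last superconducting solution disappears.

We do not address the monotonicity of $B\mapsto\la_1(B\F)$, which can fail \cite{FP}. When it fails, the corollary shows that superconducting solutions disappear and reappear exactly as $\la_1$ crosses $\kappa^2$. When it holds, there is a single transition. For instance, Léna and Sundqvist \cite{LS} proved that for a disk in a uniform field, $B\mapsto\la_1(B\F)$ is a strictly increasing bijection of $(0,\infty)$. We deduce the following.

\begin{cor}
Let $\Om$ be a disk of any radius, let $\beta=1$ and let $\kappa\geq\kappa_0$. Denote by $H_{C_3}(\kappa)$ the unique solution $H$ of $\la_1(\kappa H\F)=\kappa^2$. Then the Ginzburg-Landau equations have a superconducting solution if and only if $\sigma<H_{C_3}(\kappa)$.
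\end{cor}

\end{document}
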